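\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hmargin=2.2cm,vmargin=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcor}[introtheorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator*{\LIM}{LIM}

\begin{document}

\title{Covers, towers and periodic orbits for expansive systems with specification}
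\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bowen showed that an expansive homeomorphism with specification and entropy $h$ has a number of points of period $n$ comparable to $e^{nh}$. We prove that this number is $e^{nh}(1+O(\theta^n))$ for some $\theta<1$, and we prove the same with H\"older weights. This gives a meromorphic extension of the zeta function and a prime orbit theorem. We also show that the pressure is real analytic on lines of H\"older potentials, and that the equilibrium states are factors of Young towers with exponential tails. No smoothness, local product structure or symbolic coding is assumed. The main tool is a cover, modelled on those of Brix, Hume and Li, on which local unstable sets vary continuously.
\end{abstract}

\maketitle

\section{Introduction}

A homeomorphism $f$ of a compact metric space $X$ is \emph{expansive} if any two orbits which stay sufficiently close at all times coincide. It has \emph{specification} if any finite list of orbit segments can be traced by one periodic orbit, with a transition time which depends only on the required accuracy. Bowen \cite{Bow} showed that these two properties suffice for the basic results of the thermodynamic formalism. Every H\"older potential $\ph$ has a unique equilibrium state, and the sums
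\[
Z_n(\ph)=\sum_{p\in\Fix(f^n)}e^{\ph(p)+\ph(fp)+\dots+\ph(f^{n-1}p)}
\]
satisfy
\begin{equation}\label{eq:Bowen}
C^{-1}e^{nP(\ph)}\le Z_n(\ph)\le Ce^{nP(\ph)}
\end{equation}
for large $n$, where $P$ denotes the pressure. For $\ph=0$ this counts periodic points.

We ask whether the same two properties give the finer results known for hyperbolic sets. Does $e^{-nP(\ph)}Z_n(\ph)$ converge, is the limit $1$, and is the convergence exponential? Is the pressure analytic, so that there are no phase transitions of any order?

For mixing basic sets of Axiom A diffeomorphisms the answers are positive (see \cite{PP}). The reason is local product structure: two nearby points $x$ and $y$ determine a third, with the past of $x$ and the future of $y$. This underlies both Margulis' counting argument \cite{Mar} and the construction of Markov partitions. The latter also exist for Fried's finitely presented systems \cite{Fri}. Specification joins a past to a future only after a transition time during which the orbit is not controlled, and each use of it costs a multiplicative constant.

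For subshifts there is a substitute. Bertrand \cite{Ber} showed that a subshift with specification has a synchronizing word. This leads to countable Markov models, as in the work of Thomsen \cite{Tho} and Climenhaga \cite{Cli}. Climenhaga obtained towers, exponential mixing and analyticity of the pressure for such subshifts, also under non-uniform hypotheses, and proposed extending his results beyond shift spaces \cite[\S1.2]{Cli}. In Bowen's general setting, Haydn and Ruelle \cite{HR} identified equilibrium states with Gibbs states, and Ruelle \cite{Rue} proved a Perron--Frobenius theorem without a rate of convergence. To our knowledge the questions above have remained open there, and \eqref{eq:Bowen} is still the estimate in use (see for instance \cite[\S5]{FS}).\footnote{Exponential mixing under specification is asserted in \cite[Theorem~6.2]{Thi} for potentials with summable variations. We do not use this. In that generality it fails for the ferromagnetic Ising chain with couplings $n^{-3}$, by Griffiths' inequalities.}

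This paper answers them positively. The starting point is an idea of Brix, Hume and Li \cite{BHL}. If a transfer operator does not preserve continuous functions, they adjoin its values to $C(X)$ and pass to the Gelfand spectrum. The result is a cover of $X$, with a discontinuous section, on which the operator does preserve continuity. It generalizes the Krieger cover \cite{Kri}. They deduce a thermodynamic formalism when the construction stops after finitely many steps, which for subshifts happens exactly in the sofic case.

We apply this idea to the local unstable and local stable sets of $f$, which depend only semicontinuously on the point. Our covers satisfy no finiteness condition. Instead, we show by an entropy argument that orbit segments of almost full weight in one local unstable set equidistribute \emph{in the cover} (Theorem~\ref{thm:equi}). The covers contain an open set which does the work of a synchronizing word. It follows that a fixed past and a fixed future can be glued across all but an exponentially small part of the orbit segments compatible with both (Theorem~\ref{thm:glue}). This replaces local product structure.

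In the following statements, $f$ is an expansive homeomorphism with specification. A function is called \emph{H\"older} if its variations along orbits decay exponentially (see Section~\ref{s:prelim}). For subshifts and hyperbolic sets this is the usual notion.

\begin{introtheorem}[see Theorem~\ref{thm:count}]\label{A}
For every H\"older potential $\ph$ there is $\theta<1$ such that
\[
Z_n(\ph)=e^{nP(\ph)}\big(1+O(\theta^n)\big).
\]
In particular, $\#\Fix(f^n)=e^{nh}(1+O(\theta^n))$, where $h$ is the topological entropy.
\end{introtheorem}

\begin{introcor}[see Corollary~\ref{cor:zeta}]
The zeta function $\zeta_\ph(z)=\exp\sum_{n\ge1}Z_n(\ph)z^n/n$ extends to a disc of radius larger than $e^{-P(\ph)}$, where it has no zeros and is holomorphic apart from a simple pole at $e^{-P(\ph)}$. If $X$ has more than one point, the number of periodic orbits of length at most $n$ is asymptotic to $\frac{e^h}{e^h-1}\frac{e^{nh}}{n}$.
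\end{introcor}

The proof of Theorem~\ref{A} passes through a tower construction, which also answers the question about the pressure.

\begin{introtheorem}[see Theorems~\ref{thm:tower} and~\ref{thm:analytic}]
The equilibrium state of a H\"older potential $\ph$ is a H\"older factor of a Young tower with exponential tails. For every real H\"older function $G$, the map $t\mapsto P(\ph+tG)$ is real analytic on $\mathbb R$.
\end{introtheorem}

The same results hold for positively expansive maps with specification (Section~\ref{s:pos}). We do not treat non-uniform specification.

Besides \cite{BHL}, we borrow several techniques. The tower is built by coupling, as in \cite{You}. That a coupling yields a tower over independent symbols is an idea found in \cite{Kor}, and our regularity condition is a one-sided form of Keller's oscillation seminorms \cite{Kel}. The factor map from the tower need not be finite-to-one, so it does not count periodic points. For that we adapt Margulis' argument \cite{Mar}.

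\section{Preliminaries}\label{s:prelim}

Until Section~\ref{s:pos}, $f$ is an expansive homeomorphism of a non-empty compact metric space $(X,d)$. Intervals are intervals of integers, possibly infinite, and $d_I(x,y)=\sup_{i\in I}d(f^ix,f^iy)$. A set is \emph{$(I,r)$-separated} if $d_I(x,y)>r$ for any two of its points $x\ne y$. For finite $I$, an \emph{$I$-net} is a maximal $(I,1)$-separated subset of $X$.

We assume that $f$ has \emph{specification}. That is, for every $\delta>0$ there is $\tau\ge1$ with the following property: given finitely many finite intervals $I_j$ at mutual distance at least $\tau$, points $x_j$, and $n\ge\tau+\operatorname{diam}\bigcup_jI_j$, there is $z\in\Fix(f^n)$ with $d_{I_j}(z,x_j)\le\delta$ for all $j$. If $z$ is not required to be periodic, the outer intervals may be infinite, by compactness.

A function $G$ is \emph{H\"older} if $\sup\{|G(x)-G(y)|: d_{[-n,n]}(x,y)\le c\}$ decays exponentially in $n$, where $c$ is an expansivity constant. This depends neither on $c$ nor on the metric. We fix a real H\"older function $\ph$, and subtract a constant so that $P(\ph)=0$. We write
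\[
S_nG=\sum_{i=0}^{n-1}G\circ f^i,\qquad w_I(x)=\exp\sum_{i\in I}\ph(f^ix).
\]
The constants $C<\infty$ and $\theta\in(0,1)$ may increase from line to line. They never depend on points, intervals or times.

\subsection{Hyperbolic metrics}

By Fathi's theorem \cite[Theorem~5.1]{Fat}, we may choose $d$ so that $f$ and $f^{-1}$ are Lipschitz and
\[
\max\{d(fx,fy),d(f^{-1}x,f^{-1}y)\}\ge\min\{\lambda^{-1}d(x,y),\varepsilon\}
\]
for some $\lambda\in(0,1)$ and $\varepsilon>0$. Such properties persist if $d$ is replaced by a multiple of $d^\alpha$ with $0<\alpha\le1$. Since $f^{\pm1}$ are Lipschitz, every H\"older function is Lipschitz for some $d^\alpha$. We may therefore assume that $\varepsilon>1000$, and that $\ph$ and any one further H\"older function are Lipschitz.

If $d_{[j,k]}(x,y)\le1000$, then
\begin{equation}\label{eq:H}
d(f^ix,f^iy)\le\max\{\lambda^{i-j}d(f^jx,f^jy),\ \lambda^{k-i}d(f^kx,f^ky)\}\qquad(j\le i\le k).
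\end{equation}
Indeed, at an interior time the distance grows by a factor $\lambda^{-1}$ in one direction, and it must then keep growing in that direction. If an endpoint is infinite, the corresponding term is absent. In particular $d_\Z(x,y)\le1000$ implies $x=y$. Moreover, $w_I(x)\le Cw_I(y)$ whenever $I$ is finite and $d_I(x,y)\le1000$. We use these facts constantly. For $r\le1000$ put
\[
B_k(x,r)=\{y: d_{(-\infty,k]}(x,y)\le r\},\quad W^u_r(x)=B_0(x,r),\quad W^s_r(x)=\{y: d_{[0,\infty)}(x,y)\le r\}.
\]
By \eqref{eq:H}, $W^u_r(x)=\{y\in W^u_{1000}(x): d(x,y)\le r\}$, and likewise for $W^s_r(x)$.

\begin{lemma}\label{lem:chain}
Suppose $\lambda^{R_j}\le1/2$ and $f^{R_j}y_j\in W^s_{1/8}(y_{j+1})$ for $0\le j<m$. Then $f^{R_0+\dots+R_{j-1}}y_0\in W^s_{1/4}(y_j)$ for $0\le j\le m$.
\end{lemma}

\begin{proof}
We have $f^{R_j}W^s_{1/4}(y_j)\subseteq W^s_{1/8}(f^{R_j}y_j)\subseteq W^s_{1/4}(y_{j+1})$.
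\end{proof}

\subsection{The Gibbs property}

By Bowen's theorem (\cite{Bow}, see also \cite[\S20.3]{KH}), $\ph$ has a unique equilibrium state $\mu$. It is ergodic, and
\begin{equation}\label{eq:G}
C_r^{-1}w_I(x)\le\mu\{y: d_I(x,y)\le r\}\le C_rw_I(x)
\end{equation}
for all $x$, all finite $I$ and all small $r>0$. By \eqref{eq:H}, this extends to all $r\le1000$. In particular $\mu$ has full support. For an arbitrary set $A\subseteq X$ and finite $I$, put
\[
\|A\|_I=\mu\{y: d_I(y,A)\le1\}.
\]

\begin{lemma}\label{lem:mass}
Let $E$ be finite and $r\le100$.
\begin{enumerate}
\item If $E$ is $(I,r)$-separated and lies within $d_I$-distance $100$ of $A$, then $\sum_{e\in E}w_I(e)\le C_r\|A\|_I$.
\item If $A$ lies within $d_I$-distance $100$ of $E$, then $\|A\|_I\le C\sum_{e\in E}w_I(e)$.
\end{enumerate}
In particular, the total weight of an $I$-net lies in $[C^{-1},C]$.
\end{lemma}

\begin{proof}
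Let $A'$ be a maximal $(I,2)$-separated subset of $A$. The $d_I$-balls of radius $r/2$ about $E$ are disjoint and lie in the union of the balls of radius $200$ about $A'$. The balls of radius $1$ about $A'$ are disjoint. Now \eqref{eq:G} gives (1). Part (2) is immediate from \eqref{eq:G}.
\end{proof}

\begin{lemma}\label{lem:positive}
Let $K,L,Z\subseteq X$ be compact with $\mu(K)\mu(L)>0$, and let $N\ge0$. If $Z$ meets $W^u_1(x)\cap f^{-N}W^s_1(y)$ for all $x\in K$ and $y\in L$, then $\mu(Z)>0$.
\end{lemma}

\begin{proof}
Let $I=[-m,N+m]$ and let $E$ be a maximal $(I,1)$-separated subset of $Z$. For each $(x,y)\in K\times L$ there is $e\in E$ with $d_{[-m,0]}(x,e)\le2$ and $d_{[0,m]}(y,f^Ne)\le2$. Hence $\mu(K)\mu(L)\le C_N\sum_{e\in E}w_I(e)$. The $d_I$-balls of radius $1/2$ about $E$ are disjoint and lie in the $\lambda^m$-neighbourhood of $Z$. So the measure of this neighbourhood is bounded below independently of $m$.
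\end{proof}

\section{Local unstable sets and their covers}

\subsection{The covers}

The closed set $\{(x,y): y\in W^u_1(x)\}$ is the edge set of a topological graph over $X$ in the sense of \cite[\S3]{BHL}. We only need to know where its fibres are, so we use a transfer operator with a maximum in place of an integral. Let $\cK$ be the set of continuous functions $F\colon X\times X\to[0,\infty)$ which vanish where $d\ge1/2$, and put
\[
\Lambda^uF(x)=\max_{y\in W^u_1(x)}F(x,y)\qquad(F\in\cK).
\]
This function is upper semicontinuous, but need not be continuous.

\begin{definition}
The \emph{unstable cover} $X^u$ is the spectrum of the $C^*$-subalgebra of $\ell^\infty(X)$ generated by $C(X)$ and all $(\Lambda^uF)\circ f^i$ with $F\in\cK$ and $i\in\Z$. Replacing $f$ by $f^{-1}$ defines $\Lambda^s$ and the \emph{stable cover} $X^s$.
\end{definition}

The algebra is separable, so $X^u$ is compact and metrizable. It carries a homeomorphism lifting $f$, an equivariant projection $\pi^u\colon X^u\to X$, and an equivariant Borel section $\iota^u\colon X\to X^u$ with dense image, given by evaluation. Each $g$ in the algebra has a continuous extension $\hat g$ with $\hat g\circ\iota^u=g$. For $g=\Lambda^uF$, upper semicontinuity gives
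\begin{equation}\label{eq:usc}
\hat g\le g\circ\pi^u.
\end{equation}
Thus a point of the cover is a point of $X$ together with a possibly truncated local unstable set. We next show that truncation is negligible.

\subsection{Equidistribution in the cover}

For each $c\in X$ and Lebesgue almost every $r$, we have $\mu\{x:|d(x,c)-r|\le\delta\}=O(\delta)$, since monotone functions are differentiable almost everywhere. Cover $X$ by finitely many open balls with such radii $r\le1/8$, and let $\cP$ be the partition they generate. Its atoms have diameter at most $1/4$ and $\mu$-null boundaries. Put $\cP_I=\bigvee_{i\in I}f^{-i}\cP$.

For $v\in\cP_{[-\ell,\ell]}$, fix a version $q_v$ of $\mu(v\mid\cP_{(-\infty,-\ell)})$ which depends only on the itinerary before time $-\ell$. It is positive almost everywhere on $v$. Using also the Borel--Cantelli lemma, we find a $\sigma$-compact set $X_0$ of full measure such that, for every $y\in X_0$,
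\begin{enumerate}
\item[(a)] for all large $i$, the closed $\lambda^i$-ball about $f^{-i}y$ lies in one atom of $\cP$;
\item[(b)] $q_v(y)>0$ whenever $\ell\ge0$ and $y\in v\in\cP_{[-\ell,\ell]}$.
\end{enumerate}

\begin{lemma}\label{lem:typical}
Let $F\in\cK$ and $t>0$. For $\mu$-almost every $x$ with $\Lambda^uF(x)>t$, there is $y\in X_0\cap W^u_1(x)$ with $F(x,y)>t$.
\end{lemma}

\begin{proof}
The set of $x$ for which such a $y$ exists is $\sigma$-compact. If the lemma fails, there are $t''>t'>t$ and a compact set $K$ of positive measure on which $\Lambda^uF\ge t''$ and no such $y$ exists. Let $Z$ be the compact set of all $z$ with $z\in W^u_1(x)$ and $F(x,z)\ge t'$ for some $x\in K$. Then $Z\cap X_0=\emptyset$, so $\mu(Z)=0$.

Choose $\delta\le1/2$ so that moving the second argument by $\delta$ changes $F$ by at most $t''-t'$, and let $\tau$ be the corresponding transition time. For $x\in K$ pick $x'\in W^u_1(x)$ with $F(x,x')\ge t''$. Then $x'\in W^u_{1/2}(x)$. For any $y\in X$, specification gives $z\in W^u_\delta(x')\cap f^{-\tau}W^s_\delta(y)$, and $z\in Z\cap W^u_1(x)$. So $\mu(Z)>0$ by Lemma~\ref{lem:positive}, a contradiction.
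\end{proof}

We write $H(m)$ for the Shannon entropy of a finitely supported probability measure $m$.

\begin{theorem}\label{thm:equi}
For $n$ in an infinite subset of $\N$, let $m_n$ be a probability measure on a $([0,n],1)$-separated set $E_n\subseteq W^u_{25}(a_n)$, where $a_n\in X$. If $H(m_n)+\int S_n\ph\,dm_n\ge-o(n)$, then
\[
\frac1n\sum_{i=0}^{n-1}(\iota^u\circ f^i)_*m_n\longrightarrow\iota^u_*\mu\quad\text{weakly on }X^u.
\]
\end{theorem}

\begin{proof}
Write $\pi,\iota$ for $\pi^u,\iota^u$, and pass to a subsequence along which the averages converge to an invariant measure $\hat\mu$. Misiurewicz's proof of the variational principle \cite[Theorem~9.10]{Wal} shows that $\pi_*\hat\mu$ has entropy at least $\liminf H(m_n)/n$. So it is an equilibrium state. Hence $\pi_*\hat\mu=\mu$ and $H(m_n)\ge nh(\mu)-o(n)$.

Fix $F\in\cK$ and $t>0$, and put $g=\Lambda^uF$. It suffices to prove that
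\begin{equation}\label{eq:goal}
\hat\mu\{\hat g<t<g\circ\pi\}=0.
\end{equation}
Indeed, \eqref{eq:usc}, invariance and separability then give $\hat x=\iota(\pi\hat x)$ for $\hat\mu$-almost every $\hat x$.

Call a pair $u,v\in\cP_{[-\ell,\ell]}$ \emph{linked} if $F>t$ and $d_{[-\ell,0]}\le1$ on $u\times v$. We claim that for a linked pair,
\begin{equation}\label{eq:claim}
q_v\circ\pi=0\quad\hat\mu\text{-almost everywhere on }\{\hat g<t\}\cap\pi^{-1}(u).
\end{equation}
For $x\in E_n$ and $\ell<i<n$, set $Y_i(x)=1$ if no $y\in E_n$ in the same atom of $\cP_{[0,i-\ell)}$ as $x$ has $f^iy\in v$. Set $Y_i(x)=0$ otherwise. Then $Y_i$ is $\cP_{[0,i-\ell)}$-measurable, and $Y_i(x)=1$ implies $f^ix\notin v$.

Suppose $Y_i(x)=0$, with witness $y$, and $f^ix\in u$. Since $y\in W^u_{50}(x)$ and the itineraries agree on $[0,i-\ell)$, we have $d_{(-\infty,i-\ell)}(x,y)\le1/4$. As $u,v$ are linked, $f^iy\in W^u_1(f^ix)$ and $g(f^ix)>t$.

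Average the laws of $(\iota f^ix,Y_i(x))$ under $m_n$ over $i$, and let $\tilde\mu$ be a limit of these averages on $X^u\times\{0,1\}$. Its first marginal is $\hat\mu$. Denote the second coordinate by $Y$. The set $\{\hat g<t\}$ is open, and $u,v$ have $\mu$-null boundaries. So the two implications above pass to the limit:
\begin{equation}\label{eq:null}
\tilde\mu\big(\pi^{-1}(v)\times\{1\}\big)=0,\qquad\tilde\mu\big((\{\hat g<t\}\cap\pi^{-1}(u))\times\{0\}\big)=0.
\end{equation}

Put $\mathcal Q=\cP_{[-\ell,\ell]}$ and fix $j\ge1$. For $\ell+j\le i<n-\ell$,
\[
H_{m_n}(\cP_{[0,i+\ell]})-H_{m_n}(\cP_{[0,i-\ell)})\le H_{m_n}\big(f^{-i}\mathcal Q\mid f^{-i}\cP_{[-\ell-j,-\ell)}\vee Y_i\big).
\]
The left sides sum to $(2\ell+1)H(m_n)-O(1)$. Conditional entropy is concave in the measure. Dividing by $n$, and letting first $n$ and then $j$ tend to infinity, we obtain
\[
H_{\tilde\mu}(\mathcal Q\mid\cP_{(-\infty,-\ell)}\vee Y)\ge(2\ell+1)h(\mu)\ge H_\mu(\mathcal Q\mid\cP_{(-\infty,-\ell)}),
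\]
where partitions are pulled back by $\pi$. So equality holds, and $Y$ is conditionally independent of $\mathcal Q$ given $\cP_{(-\infty,-\ell)}$. By the first equation in \eqref{eq:null}, $q_v\circ\pi=0$ almost everywhere on $\{Y=1\}$. The second equation now gives \eqref{eq:claim}.

Finally, for almost every $x$ with $g(x)>t$, take $y$ from Lemma~\ref{lem:typical}. Then $y\in W^u_{1/2}(x)$. For large $\ell$, the atoms $u\ni x$ and $v\ni y$ of $\cP_{[-\ell,\ell]}$ are linked, and by (a) the itineraries of $x$ and $y$ agree before time $-\ell$. Hence $q_v(x)=q_v(y)>0$ by (b). There are only countably many linked pairs, so \eqref{eq:claim} implies \eqref{eq:goal}.
\end{proof}

\subsection{A synchronizing set}

The next lemma is a weak counterpart of Bertrand's theorem \cite{Ber}.

\begin{lemma}\label{lem:magnet}
There are $N\ge1$, $z_*\in X$ and non-empty open sets $U,V$ such that for all $x\in U$ and $y\in V$ there is a unique point $z=\langle x,y\rangle$ with
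\[
z\in W^u_{1/8}(x),\qquad d_{[0,N]}(z,z_*)\le1/8,\qquad f^Nz\in W^s_{1/8}(y).
\]
\end{lemma}

\begin{proof}
Let $N$ be the transition time for $1/8$. Cover $X$ by finitely many closed $d_{[0,N]}$-balls of radius $1/8$. For each ball, the pairs $(x,y)$ such that it meets $W^u_{1/8}(x)\cap f^{-N}W^s_{1/8}(y)$ form a closed set. These sets cover $X\times X$, so one of them has non-empty interior. Uniqueness follows from expansivity.
\end{proof}

Fix $\rho\in(0,1/8]$ and non-empty open sets $U',V'$ whose closed $2\rho$-neighbourhoods lie in $U$ and $V$, respectively.

\begin{lemma}\label{lem:closing}
Let $m$ be sufficiently large. If $d(x,V')\le\rho$ and $f^mx\in U$, there is $p\in\Fix(f^{m+N})$ with $d_{[0,m]}(p,x)\le1/2$ and $d_{[0,N]}(f^mp,z_*)\le1/2$.
\end{lemma}

\begin{proof}
Put $n=m+N$. As $W^u_\rho(x)\subseteq V$, we can define $\gamma(y)=f^{-m}\langle f^mx,y\rangle$ on $W^u_\rho(x)$. Its values lie in $B_m(x,1/8)\subseteq W^u_\rho(x)$, and $f^n\gamma(y)\in W^s_{1/8}(y)$. By Lemma~\ref{lem:chain}, each point $f^{in}\gamma^{2j}(x)$ with $0\le i<2j$ satisfies the two inequalities required of $p$. If $p$ is a limit point of $f^{jn}\gamma^{2j}(x)$, then $f^{in}p$ satisfies them for every $i\in\Z$. Hence $d_\Z(p,f^np)\le1$, and $f^np=p$.
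\end{proof}

Choose $F_1,F_2\in\cK$ which are positive exactly at the pairs $(x,y)$ with $d(x,y)<1/2$ and $y\in U'$, respectively $y\in V'$. Let $\Sigma$ be the set of pairs $(x,y)\in X\times X$ with
\[
d_{[0,N]}(x,z_*)<\tfrac12,\qquad d_{[0,N]}(y,z_*)<\tfrac12,\qquad\Lambda^uF_1(x)>0,\qquad\Lambda^sF_2(f^Ny)>0.
\]
The same inequalities define an \emph{open} set $\hat\Sigma\subseteq X^u\times X^s$ whose pre-image under $\iota^u\times\iota^s$ is $\Sigma$.

If $(x,y)\in\Sigma$, there are $x'\in W^u_{1/2}(x)\cap U'$ and $y'\in W^s_{1/2}(f^Ny)\cap V'$. The point $z=\langle x',y'\rangle$ then satisfies
\begin{equation}\label{eq:sync}
d_{(-\infty,N]}(z,x)\le1,\qquad d_{[0,\infty)}(z,y)\le1.
\end{equation}
So pairs in $\Sigma$ can be glued without a transition time.

\begin{proposition}\label{prop:visit}
Let $a,b\in X$ and $n\ge0$. Let $A$ be the set of $y\in f^{-n}W^s_{25}(b)$ for which there is $x\in W^u_{25}(a)$ with $d_{[0,n]}(x,y)\le25$ and $(f^ix,f^iy)\notin\Sigma$ for all $0\le i\le n-N$. Then $\|A\|_{[0,n]}\le C\theta^n$.
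\end{proposition}

\begin{proof}
Suppose not. By Lemma~\ref{lem:mass}, for infinitely many $n$ there are $a_n,b_n$ and a $([0,n],100)$-separated subset $E_n$ of the corresponding set $A$ with $\sum_{y\in E_n}e^{S_n\ph(y)}\ge e^{-o(n)}$. Let $m_n$ be the probability measure on $E_n$ proportional to $e^{S_n\ph}$. Then $H(m_n)+\int S_n\ph\,dm_n\ge-o(n)$. Choose a witness $x(y)$ for each $y\in E_n$. The witnesses are $([0,n],50)$-separated, and $|S_n\ph(x(y))-S_n\ph(y)|\le C$.

Average the laws of $(\iota^uf^ix(y),\iota^sf^iy)$ over $0\le i<n$, and take a limit on $X^u\times X^s$. By Theorem~\ref{thm:equi}, its first marginal is $\iota^u_*\mu$. By the same theorem for $f^{-1}$ and $f^n_*m_n$, its second marginal is $\iota^s_*\mu$. By \eqref{eq:H}, it is carried by pairs with the same projection to $X$. So it equals $(\iota^u,\iota^s)_*\mu$. The averages give mass at most $N/n$ to the open set $\hat\Sigma$. Hence $\mu\{z:(z,z)\in\Sigma\}=0$.

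Now take compact sets $K\subseteq U'$ and $L\subseteq V'$ of positive measure. The compact set $\{\langle x,y\rangle: x\in K,\,y\in L\}$ has positive measure by Lemma~\ref{lem:positive}, and each of its points $z$ has $(z,z)\in\Sigma$. This is a contradiction.
\end{proof}

\subsection{Gluing across a window}

\begin{definition}
A \emph{frame} is a triple of intervals $(I^-,J,I^+)$ with $J$ finite, $\max I^-=\min J$ and $\min I^+=\max J$. A pair $(x,y)$ \emph{glues} in this frame if there is a point $z$ with
\[
d_{I^-}(z,x)\le\rho,\qquad d_{I^+}(z,y)\le\rho,\qquad\max\{d_J(z,x),d_J(z,y)\}\le d_J(x,y)+\rho.
\]
\end{definition}

\begin{theorem}\label{thm:glue}
Let $(I^-,J,I^+)$ be a frame and $a,b\in X$. Let $A$ be the set of $y$ with $d_{I^+}(y,b)\le10$ for which there is $x$ such that $d_{I^-}(x,a)\le10$, $d_J(x,y)\le10$, and $(x,y)$ does not glue. Then $\|A\|_J\le C\theta^{|J|}$.
\end{theorem}

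\begin{proof}
We may assume that $J=[0,n]$ with $12\lambda^n\le\rho/2$. Let $\tau$ be the transition time for $\rho/2$, and let $(x,y)$ be a pair as in the statement.

If $I^-$ is infinite, put $\tilde x=x$. If $I^-=[-m,0]$, choose $\tilde x$ with $d_{[-m,\infty)}(\tilde x,x)\le\rho/2$ and $d_{(-\infty,-m-\tau]}(\tilde x,a)\le\rho/2$. Sort the points $\tilde x$ into a bounded number of classes of $d_{[-m-\tau,-m]}$-diameter at most $1$. Each class lies in one set $W^u_{25}(a')$. In the same way we replace $y$ by $\tilde y$, where $f^n\tilde y$ lies in one of a bounded number of sets $W^s_{25}(b')$. We have $d_J(\tilde x,\tilde y)\le11$.

Suppose $(f^i\tilde x,f^i\tilde y)\in\Sigma$ for some $0\le i\le n-N$. By \eqref{eq:sync} there is $z$ with $d_{(-\infty,n]}(z,\tilde x)\le12$ and $d_{[0,\infty)}(z,\tilde y)\le12$. By \eqref{eq:H}, $d_{I^-}(z,x)\le\rho$ and $d_{I^+}(z,y)\le\rho$. Applying \eqref{eq:H} on $J$ gives the remaining bound, so $(x,y)$ glues.

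Hence there is no such $i$, and $\tilde y$ lies in one of a bounded number of the sets in Proposition~\ref{prop:visit}. Since $d_J(y,\tilde y)\le1$, Lemma~\ref{lem:mass} completes the proof.
\end{proof}

\section{Towers}

\subsection{Means on local unstable sets}

Let $\cB$ be the space of bounded real functions on $X$ which vanish outside finitely many sets $W^u_1(a)$. No measurability is required. By \eqref{eq:H} and compactness, each set $f^kW^u_{100}(a)$ is covered by finitely many sets $W^u_r(a')$, for any $r>0$. So its indicator lies in $\cB$, and $\cB$ is invariant under $f^{\pm1}$.

Fix $o\in X$ and a Banach limit $\LIM$. Let $\chi(x)=1-d(x,o)$ on $W^s_1(o)$ and $\chi=0$ elsewhere. For $u\in\cB$ put
\[
M_T(u)=\sum_{x\in X}u(x)e^{S_T\ph(x)}\chi(f^Tx),\qquad M(u)=\LIM_{T\to\infty}M_T(u).
\]
The set $W^u_{100}(a)\cap f^{-T}W^s_{100}(o)$ is $([0,T],1)$-separated, by expansivity. So these sums are finite and bounded in $T$, and $M$ is a positive linear functional. We write $M(A)$ for $M(1_A)$.

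\begin{lemma}\label{lem:M}
The functional $M$ has the following properties.
\begin{enumerate}
\item $M(u)=M\big((e^{S_k\ph}u)\circ f^{-k}\big)$ for $k\ge0$.
\item $C_r^{-1}e^{S_k\ph(x)}\le M(B_k(x,r))\le Ce^{S_k\ph(x)}$ for $k\ge0$ and $0<r\le100$.
\item Let $1_D,1_{D'}\in\cB$, and let $\kappa\colon D\to D'$ be a bijection with $\kappa x\in W^s_{10}(x)$. Put $\mathcal J(x)=\exp\sum_{i\ge0}[\ph(f^i\kappa x)-\ph(f^ix)]$. Then $M(1_{D'}u)=M(1_D(u\circ\kappa)\mathcal J)$ for all bounded $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the shift invariance of $\LIM$. It reduces (2) to $k=0$, where the upper bound was just noted. For the lower bound, let $\tau$ be the transition time for $\delta=\min\{r,1/4\}$. For each $e$ in a $[\tau,T-\tau]$-net, specification gives $z\in W^u_\delta(x)\cap f^{-T}W^s_\delta(o)$ with $d_{[\tau,T-\tau]}(z,e)\le\delta$. These points are distinct, so Lemma~\ref{lem:mass} applies.

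For (3), if $\chi(f^Tx)$ or $\chi(f^T\kappa x)$ is non-zero, then both $f^Tx$ and $f^T\kappa x$ lie in $W^s_{11}(o)$. There $\chi=\max\{0,1-d(\cdot,o)\}$, so the two values differ by at most $10\lambda^T$. Moreover $e^{S_T\ph(\kappa x)-S_T\ph(x)}\to\mathcal J(x)$ uniformly. So the identity holds for $M_T$ up to an error tending to zero.
\end{proof}

\subsection{Copies of a reference set}

Fix $y_*\in V'$ and put $W=W^u_\rho(y_*)\subseteq V$. Let $\psi$ be the multiple of $1_W\max\{0,\rho/2-d(\cdot,y_*)\}$ with $M(\psi)=1$. It is Lipschitz on $W^u_{100}(y_*)$.

By specification there is $N_1$ such that for each $x\in X$ we can choose $x^\sharp\in U\cap f^{N_1}W^u_{1/8}(x)$. Put $N_2=N_1+N$ and $g_x(y)=f^{-N_1}\langle x^\sharp,y\rangle$. For $y,y'\in W$,
\begin{equation}\label{eq:copy}
g_x(y)\in W^u_{1/4}(x),\qquad f^{N_2}g_x(y)\in W^s_{1/8}(y),\qquad d_{(-\infty,N_2]}(g_x(y),g_x(y'))\le1/4.
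\end{equation}
In particular $g_x$ is injective on $W$. Let $\alpha_x$ vanish outside $g_x(W)$, and for $z=g_x(y)$ put
\[
\alpha_x(z)=\psi(y)\exp\Big(-S_{N_2}\ph(z)+\sum_{i\ge0}[\ph(f^iy)-\ph(f^{N_2+i}z)]\Big).
\]
Then $\alpha_x\le C$. By Lemma~\ref{lem:M}, $M(\alpha_xG)=M(\psi\cdot G\circ g_x)$ for all bounded $G$.

The set $g_x(W)$ need not be relatively open in its local unstable set. The gluing theorem shows that it can nevertheless be approximated well from outside. For a function $u$, let $u^{[k]}(z)$ and $u_{[k]}(z)$ be its supremum and infimum over $B_k(z,1)$.

\begin{lemma}\label{lem:outer}
There is $\vartheta\in[\lambda^{1/2},1)$ such that $M(\alpha_x^{[k]}-\alpha_x)\le C\vartheta^k$ for all $x\in X$ and $k\ge0$.
\end{lemma}

\begin{proof}
We omit the index $x$, and estimate $M(\alpha^{[N_2+k]}-\alpha)$ for large $k$. Use the frame $((-\infty,0],[0,k],[k,\infty))$. Let $A$ be the set of $v\in W^u_2(f^{N_2}g(y_*))$ for which some $y'\in W$ has $d_{[0,k]}(y',v)\le2$ while $(y',v)$ does not glue.

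We first show that $M(A)\le C\theta^k$. Let $T>k$. To each $v\in A$ with $\chi(f^Tv)>0$, assign a nearest point $e$ of a $[0,k]$-net and a nearest point $e'$ of a $[k,T]$-net. These determine $v$, and its weight in $M_T$ is at most $Cw_{[0,k]}(e)w_{[k,T]}(e')$. Points $v$ with the same $e'$ are within $d_{[k,\infty)}$-distance $2$ of each other. So by Theorem~\ref{thm:glue} with $a=y_*$ and Lemma~\ref{lem:mass}, the points $e$ occurring with a given $e'$ have total weight at most $C\theta^k$. Summing over $e'$ proves the claim. Hence also $M(f^{-N_2}A)\le C\theta^k$.

Now let $z\notin f^{-N_2}A$, and suppose that $z'=g(y')\in B_{N_2+k}(z,1)$ with $\psi(y')>0$. By \eqref{eq:copy}, $v=f^{N_2}z$ lies in $W^u_2(f^{N_2}g(y_*))$ and $d_{[0,k]}(y',v)\le2$. So $(y',v)$ glues to a point $y\in B_k(y',3)\cap W^s_3(v)$. Then $d(y,y')\le3\lambda^k\le\rho/2$, so $y\in W$. By \eqref{eq:copy}, $d_\Z(g(y),z)\le4$, and hence $z=g(y)$.

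Compare the formulas for $\alpha(z)$ and $\alpha(z')$. Their terms with $i\le k/2$ differ by at most $C\lambda^{k-i}$, and each later term is at most $C\lambda^i$ in absolute value. The other factors differ by at most $C\lambda^k$. So $\alpha(z')\le\alpha(z)+C\lambda^{k/2}$. Since $\alpha^{[N_2+k]}$ is bounded and vanishes outside $W^u_2(x)$, the lemma follows.
\end{proof}

\subsection{Construction of the tower}

\begin{proposition}\label{prop:ifs}
There are a countable set $\mathfrak b$, a probability vector $(p_b)_{b\in\mathfrak b}$ with positive entries, maps $\gamma_b\colon W\to W$ and integers $R_b$ with the following properties.
\begin{enumerate}
\item The $R_b$ have greatest common divisor $1$, $\lambda^{R_b-1}\le1/2$, and $\sum_{R_b>n}p_b\le C\theta^n$.
\item $f^{R_b}\gamma_b(y)\in W^s_{1/8}(y)$ and $d_{(-\infty,R_b]}(\gamma_b(y),\gamma_b(y'))\le1/4$ for $y,y'\in W$.
\item $M(\psi G)=\sum_bp_bM(\psi\cdot G\circ\gamma_b)$ for all bounded $G$.
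\end{enumerate}
\end{proposition}

\begin{proof}
Call a function $0\le u\le\psi$ with $M(u)>0$ \emph{$t$-regular} if
\[
M(u-u_{[t+k]})\le\tfrac12\vartheta^kM(u)\qquad\text{for all }k\ge0.
\]
Since $\psi-\psi_{[k]}\le C\lambda^k1_W$, the function $\psi$ is $L$-regular for all large $L$.

Let $u$ be $t$-regular. Choose a maximal $((-\infty,t],1/2)$-separated subset $\{x_j\}$ of $W$. It is finite. The sets $B_t(x_j,1/2)$ cover $W$, and the sets $B_t(x_j,1/4)$ are disjoint. Let $c_j$ be the infimum of $u$ on $B_t(x_j,1/2)$. On this set $u_{[t]}\le c_j$, so
\begin{equation}\label{eq:cj}
\tfrac12M(u)\le M(u_{[t]})\le C\sum_jc_je^{S_t\ph(x_j)}.
\end{equation}
Discard the indices with $c_j=0$, and put
\[
\gamma_j=f^{-t}\circ g_{f^tx_j},\qquad\beta_j=e^{-S_t\ph}\,(\alpha_{f^tx_j}\circ f^t).
\]
Then $\gamma_j(W)\subseteq B_t(x_j,1/4)\subseteq\{u>0\}\subseteq W$, and $\gamma_j$ satisfies (2) with $R=t+N_2$. The function $\beta_j$ vanishes outside $B_t(x_j,1/4)$. Also $S_t\ph$ varies by at most $C\lambda^k$ on each set $B_{t+k}(z,1)$. So Lemmas~\ref{lem:M} and~\ref{lem:outer} give
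\[
M(\beta_jG)=M(\psi\cdot G\circ\gamma_j),\qquad\beta_j\le Ce^{-S_t\ph(x_j)},\qquad M(\beta_j^{[t+k]}-\beta_j)\le C\vartheta^k.
\]

Let $\eta\in(0,1/2]$, and choose numbers $p_j$ proportional to $c_je^{S_t\ph(x_j)}$ with sum $\eta M(u)$. By \eqref{eq:cj}, $p_j\beta_j\le C\eta c_j$. We fix $\eta$, independently of $u$ and $t$, so that $p_j\beta_j\le c_j$. Then $u'=u-\sum_jp_j\beta_j$ is non-negative, $M(u')=(1-\eta)M(u)$, and
\[
M(u'-u'_{[t+k]})\le M(u-u_{[t+k]})+\sum_jp_jM(\beta_j^{[t+k]}-\beta_j)\le C\vartheta^kM(u').
\]
So $u'$ is $(t+L)$-regular once $L$ exceeds a constant independent of $u$ and $t$.

Fix a large $L$ coprime to $N_2$. Start with $u=\psi$ and apply this step at the times $t=L,2L,3L,\dots$. Let $\mathfrak b$ consist of all the indices produced. Those from the $m$-th step have $R_b=mL+N_2$ and total mass $\eta(1-\eta)^{m-1}$, which gives (1). The remainder after $m$ steps has mass $(1-\eta)^m$, which gives (3).
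\end{proof}

Consider the Markov chain with states $(b,l)$, $0\le l<R_b$. It moves from $(b,l)$ to $(b,l+1)$ if $l<R_b-1$, and from $(b,R_b-1)$ to $(b',0)$ with probability $p_{b'}$. Let $\Delta$ be its two-sided path space, with shift $\sigma$ and stationary measure $m$. This is a Young tower with exponential tails. A \emph{renewal} is a time at which $l=0$. For a word $\mathbf b=b_1\cdots b_j$, put $\gamma_{\mathbf b}=\gamma_{b_1}\circ\dots\circ\gamma_{b_j}$, $p_{\mathbf b}=\prod_ip_{b_i}$ and $R_{\mathbf b}=\sum_iR_{b_i}$. Let $\|\cdot\|_{\rm Lip}$ be the supremum norm plus the Lipschitz constant.

\begin{theorem}\label{thm:tower}
There is a map $\Pi\colon\Delta\to X$ with $\Pi\circ\sigma=f\circ\Pi$ and $\Pi_*m=\mu$, such that $d(\Pi\omega,\Pi\omega')\le\lambda^n$ whenever $\omega$ and $\omega'$ agree on $[-n,n]$. Moreover, $M(\psi\cdot G\circ f^t)\to\mu(G)$ as $t\to\infty$ for continuous $G$. For Lipschitz $G$ and $G'$,
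\begin{equation}\label{eq:mix}
|\mu(G\cdot G'\circ f^n)-\mu(G)\mu(G')|\le C\theta^n\|G\|_{\rm Lip}\|G'\|_{\rm Lip}.
\end{equation}
\end{theorem}

\begin{proof}
Attach the point $f^l\gamma_b(y_*)$ to the state $(b,l)$. By Lemma~\ref{lem:chain} and Proposition~\ref{prop:ifs}(2), for any $y\in W$ the orbit of $\gamma_{\mathbf b}(y)$ stays within $1/2$ of the points attached to the path of $\mathbf b$. By compactness and expansivity, each $\omega\in\Delta$ is traced within $1/2$ by the orbit of a unique point $\Pi\omega$. This map is equivariant, and the distance estimate follows from \eqref{eq:H}.

The chain mixes exponentially fast, by the usual renewal argument. By Proposition~\ref{prop:ifs}(1), $(1-\sum_bp_bz^{R_b})^{-1}$ is meromorphic on a disc of radius larger than $1$, with a simple pole at $1$ and no other. So the probability of a renewal at time $n$, given one at time $0$, converges exponentially fast. Outside an event of probability $C\theta^n$, there are renewals in $(n/4,n/3]$ and in $[2n/3,3n/4)$. Decompose according to the first of the former and the last of the latter. This shows that functions bounded by $1$ of the path up to time $n/4$ and from time $3n/4$ on have covariance at most $C\theta^n$. As $G\circ\Pi$ is within $C\lambda^{n/4}\|G\|_{\rm Lip}$ of a function of the states in $[-n/4,n/4]$, we obtain \eqref{eq:mix} for the measure $\Pi_*m$.

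Let $G$ be continuous. Iterating Proposition~\ref{prop:ifs}(3) gives
\[
M(\psi\cdot G\circ f^t)=\sum_{\mathbf b\in\mathfrak b^{2t+1}}p_{\mathbf b}\,M(\psi\cdot G\circ f^t\circ\gamma_{\mathbf b}).
\]
If $\omega$ starts the word $\mathbf b$ at time $0$, then $d(f^t\gamma_{\mathbf b}(y),\Pi\sigma^t\omega)\le\lambda^t$. So up to $o(1)$, the right side is the expectation of $G\circ\Pi\circ\sigma^t$ given a renewal at time $0$. By mixing, it tends to $(\Pi_*m)(G)$.

It remains to identify $\Pi_*m$. Let $G\ge0$, and let $\{x_j\}$ be a maximal $([0,2t],1)$-separated subset of $W$. The sets $B_{2t}(x_j,1)$ cover $W$. By Lemma~\ref{lem:M}(2), \eqref{eq:G} and invariance of $\mu$,
\[
M(\psi\cdot G\circ f^t)\le C\sum_jw_{[0,2t]}(x_j)G(f^tx_j)+o(1)\le C\mu(G)+o(1).
\]
So the invariant probability measure $\Pi_*m$ is at most $C\mu$. It equals $\mu$ by ergodicity.
\end{proof}

\subsection{Analyticity of the pressure}

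\begin{theorem}\label{thm:analytic}
For every real H\"older function $G$, the map $t\mapsto P(\ph+tG)$ is real analytic on $\mathbb R$.
\end{theorem}

\begin{proof}
Since $\ph$ is arbitrary, it suffices to work near $t=0$. We may assume that $G$ is Lipschitz. For $u\colon W\to\mathbb C$ put
\[
\var_ku=\sup\{|u(y)-u(y')|: d_{[0,k]}(y,y')\le1\},\qquad\|u\|=\|u\|_\infty+\sup_{k\ge0}\lambda^{-k/2}\var_ku.
\]
The functions of finite norm form a Banach algebra, and $\var_0u$ is the oscillation of $u$ on $W$. If $d_{[0,k]}(y,y')\le1$, then $d_{(-\infty,R_b+k]}(\gamma_by,\gamma_by')\le5/4$. By \eqref{eq:H}, it follows that $\var_k(u\circ\gamma_b)\le\var_{k+1}u$. Put
\[
G_b(y)=\lim_{T\to\infty}\big(S_{R_b+T}G(\gamma_by)-S_TG(y)\big).
\]
Splitting the series at $k/2$ as in Lemma~\ref{lem:outer} gives $\|G_b\|\le CR_b$. By Proposition~\ref{prop:ifs}(1), the operators
\[
\cL_{s,t}u=\sum_bp_b\,e^{tG_b-sR_b}\,(u\circ\gamma_b)
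\]
are therefore analytic in $(s,t)$ near $(0,0)\in\mathbb C^2$.

The operator $\cL_{0,0}$ fixes the constants and has spectral radius at most $\lambda^{1/2}$ modulo constants. So $1$ is a simple isolated eigenvalue. It continues to an analytic eigenvalue $E(s,t)$ of $\cL_{s,t}$, with $\partial_sE(0,0)=-\sum_bp_bR_b<0$. For small real $(s,t)$, this eigenvalue is real and has a real eigenfunction uniformly close to $1$. Let $s(t)$ be the analytic solution of $E(s(t),t)=1$ with $s(0)=0$. For small real $(s,t)$, the series $\sum_j(\cL_{s,t}^j1)(y_*)$ converges exactly when $E(s,t)<1$, that is, when $s>s(t)$.

The functions $G_b$ telescope along words, so this series is comparable to
\[
\sum_{\mathbf b}p_{\mathbf b}\exp\big(tS_{R_{\mathbf b}}G(\gamma_{\mathbf b}y_*)-sR_{\mathbf b}\big).
\]
This converges exactly when $\sum_ne^{-sn}\mu(e^{tS_nG})$ does. To see this, write $\mu=\Pi_*m$ and cut the path on $[0,n)$ at its renewals. The incomplete blocks have bounded total contribution for small $(s,t)$, because the tails are exponential. For the converse, keep only the paths with renewals at $0$ and $n$.

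By \eqref{eq:G}, $\mu(e^{tS_nG})$ is comparable to the sum of $e^{S_n(\ph+tG)}$ over a $[0,n)$-net. By expansivity, its exponential growth rate is $P(\ph+tG)$ (see \cite[Theorem~9.6]{Wal}), which is small for small $t$. Hence $P(\ph+tG)=s(t)$.
\end{proof}

\section{Periodic orbits}

An orbit which returns close to its starting point after $n$ steps should split into a periodic orbit and an orbit from which this loop has been removed. We show that this correspondence is a bijection up to exponentially small errors, and then apply \eqref{eq:mix}.

\subsection{Removing a loop}

For any bounded real function $G$ on $X$, put
\[
\nu(G)=\LIM_{t\to\infty}M(\psi\cdot G\circ f^t).
\]
This is a positive functional. By Theorem~\ref{thm:tower}, it agrees with $\mu$ on continuous functions.

\begin{lemma}\label{lem:loop}
Let $n\ge0$, and let $\kappa\colon D\to D'$ be a bijection between subsets of $X$ with $\kappa z\in W^u_{10}(z)\cap W^s_{10}(f^nz)$. Then $\nu(1_{D'}u)=\nu(1_D(u\circ\kappa)\mathcal J)$ for all bounded $u$, where
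\[
\log\mathcal J(z)=-S_n\ph(z)+\sum_{i<0}[\ph(f^i\kappa z)-\ph(f^iz)]+\sum_{i\ge0}[\ph(f^i\kappa z)-\ph(f^{n+i}z)].
\]
\end{lemma}

\begin{proof}
For fixed $t$, only those $z$ matter for which $f^{-t}z$ or $f^{-t}\kappa z$ lies in $W$. Then both lie in $W^u_{11}(y_*)$. The map $f^{-t}z\mapsto f^{-t}\kappa z$ is the composition of $f^{t+n}$, the map $f^nz\mapsto\kappa z$, and $f^{-t}$. By Lemma~\ref{lem:M}(1) and (3), its Jacobian for $M$ is $\mathcal J(z)$ with the first sum restricted to $i\ge-t$. Also $|\psi(f^{-t}z)-\psi(f^{-t}\kappa z)|\le C\lambda^t$. Now let $t\to\infty$.
\end{proof}

Let $n$ be large and $1\le k\le n/4$. Put
\[
K=[-k,k],\qquad I=[k,n-k],\qquad O_c=\{z: d_K(z,c)\le2\}\quad(c\in X).
\]

\begin{definition}
A point $z\in X$ and a pair $(x,p)\in X\times\Fix(f^n)$ are \emph{matched} if
\[
d_{(-\infty,k]}(z,x)\le10,\qquad d_{[-k,n+k]}(z,p)\le10,\qquad d_{[-k,\infty)}(f^nz,x)\le10.
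\]
\end{definition}

By expansivity, each point and each pair has at most one match. We measure the unmatched ones by
\begin{align*}
\epsilon_1(c)&=\nu\{z\in O_c\cap f^{-n}O_c: z\text{ has no match}\},\\
\epsilon_2(c)&=\sum_{p\in O_c\cap\Fix(f^n)}e^{S_n\ph(p)}\,\nu\{x\in O_c:(x,p)\text{ has no match}\}.
\end{align*}

\begin{proposition}\label{prop:errors}
For every $(K,1)$-separated set $E$,
\[
\sum_{c\in E}\frac{\epsilon_1(c)+\epsilon_2(c)}{w_K(c)}\le Cn\theta^k.
\]
\end{proposition}

\begin{proof}
The functional $\nu$ is an iterated Banach limit of the functionals $G\mapsto M_{t+T}(\psi\cdot G\circ f^t)$. So it suffices to prove the bound for these, uniformly in $t,T>2n$. Such a functional is carried by the finite set $\Omega=f^tW\cap f^{-T}W^s_1(o)$, and gives $z$ mass at most $Cw_{[-t,T]}(z)$. Any two points of $\Omega$ are within distance $2$ at all times outside $(-t,T)$.

We encode the terms of both sums by tuples $(e^-,c,e,e^+)$ with $c\in E$.
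\begin{itemize}
\item For $z\in\Omega\cap O_c\cap f^{-n}O_c$, let $e^-,e,e^+$ be nearest points to $z$ in fixed nets for $[-t,-k]$, $I$ and $[n+k,T]$.
\item For $x\in\Omega\cap O_c$ and $p\in O_c\cap\Fix(f^n)$, let $e^-,e^+$ be nearest points to $x$ in nets for $[-t,-k]$ and $[k,T]$, and let $e$ be a nearest point to $p$ in the $I$-net.
\end{itemize}
In each case the tuple determines the term, by expansivity. After division by $w_K(c)$, the term is at most $C$ times the product of the weights of the four entries, each taken on its own interval.

Call a family of tuples \emph{negligible} if, whenever the other three entries are fixed, $c$ lies within $d_K$-distance $10$ of a set $A$ with $\|A\|_K\le C\theta^k$. We also call it negligible if the same holds for $e$ and $I$ in place of $c$ and $K$. By Lemma~\ref{lem:mass}, a negligible family contributes at most $C\theta^k$. We cover the unmatched terms by $O(n)$ negligible families.

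\emph{Points $z$.} First consider $(z,f^nz)$ in the frame $((-\infty,-k],K,[k,\infty))$. We have $d_K(z,f^nz)\le4$. The entries $e^-$ and $e^+$ determine $z$ and $f^nz$ on the respective outer intervals up to distance $2$. By Theorem~\ref{thm:glue}, the pair glues outside a negligible family. The resulting point $x$ satisfies the first and third conditions for a match.

Next, the entries $e^-,c,e^+$ place $f^kz$ in one set $W^u_4(a)$ and $f^{n-k}z$ in one set $W^s_4(b)$. By Proposition~\ref{prop:visit}, outside a negligible family there is $i\in[k,n-k-N]$ with $(f^iz,f^iz)\in\Sigma$. Then there are $x'$ and $y'$ with
\[
f^ix'\in U',\quad d_{(-\infty,i]}(x',z)\le\tfrac12,\qquad f^{i+N}y'\in V',\quad d_{[i+N,\infty)}(y',z)\le\tfrac12.
\]
Consider $(f^ny',x')$ in the frame $([i+N-n,-k],K,[k,i])$. We have $d_K(f^ny',x')\le5$, and Theorem~\ref{thm:glue} applies with $a=f^ne$ and $b=e$. So, outside one negligible family for each $i$, this pair glues to a point $z'$. Then $d(f^{i+N-n}z',V')\le\rho$ and $f^iz'\in U$. Lemma~\ref{lem:closing} gives $p\in\Fix(f^n)$ with
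\[
d_{[i+N-n,i]}(p,z')\le\tfrac12,\qquad d_{[0,N]}(f^ip,z_*)\le\tfrac12.
\]
Checking the intervals $[-k,i]$, $[i,i+N]$ and $[i+N,n+k]$ separately, we find $d_{[-k,n+k]}(z,p)\le7$. So $z$ is matched with $(x,p)$.

\emph{Pairs $(x,p)$.} Here $d_K(x,p)\le4$. Consider $(x,p)$ in the frame $((-\infty,-k],K,I)$, and $(p,x)$ in the frame $(I-n,K,[k,\infty))$. In both cases $e^-,e,e^+$ determine the orbits on the outer intervals up to distance $2$. By Theorem~\ref{thm:glue}, outside two negligible families these pairs glue to points $z_1$ and $f^nz_2$, respectively. They satisfy
\begin{gather*}
d_{(-\infty,k]}(z_1,x)\le5,\qquad d_K(z_1,p)\le5,\qquad d_I(z_1,p)\le\rho,\\
d_{[-k,\infty)}(f^nz_2,x)\le5,\qquad d_K(f^nz_2,p)\le5,\qquad d_I(z_2,p)\le\rho.
\end{gather*}
Finally consider $(z_1,z_2)$ in the frame $((-\infty,k],I,[n-k,\infty))$. The entries $e^-,c,e^+$ determine $x$, and Theorem~\ref{thm:glue} applies with $a=x$ and $b=f^{-n}x$. So outside one more negligible family, this pair glues to a point $z$. This point is matched with $(x,p)$.
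\end{proof}

\subsection{The count}

Recall that we normalized $P(\ph)=0$, so the following is Theorem~\ref{A}.

\begin{theorem}\label{thm:count}
We have $|Z_n(\ph)-1|\le C\theta^n$.
\end{theorem}

\begin{proof}
Put $\Per(\xi)=\sum_{p\in\Fix(f^n)}e^{S_n\ph(p)}\xi(p)$. Let $c\in X$ and write $w=w_K(c)$. Let $\xi^\pm\ge0$ be functions with $\|\xi^\pm\|_{\rm Lip}\le C$ which vanish outside the closed ball of radius $2$ about $f^{\pm k}c$. Define
\begin{equation}\label{eq:test}
\xi(z)=\begin{cases}\xi^-(f^{-k}z)\,\xi^+(f^kz)&\text{if }d_K(z,c)\le100,\\0&\text{otherwise.}\end{cases}
\end{equation}
By \eqref{eq:H}, $\xi$ vanishes outside $O_c$. So $\xi$ has bounded Lipschitz norm for $d_K$, and $\|\xi\|_{\rm Lip}\le Ce^{Ck}$.

Suppose that $z$ and $(x,p)$ are matched. By \eqref{eq:H}, the points $f^{-k}z$, $f^kz$, $f^{n-k}z$, $f^{n+k}z$ are within $10\lambda^{2k}$ of $f^{-k}x$, $f^kp$, $f^{-k}p$, $f^kx$, respectively. If $\xi(z)\xi(f^nz)$ or $\xi(x)\xi(p)$ is non-zero, then $z$, $f^nz$, $x$ and $p$ are all within $d_K$-distance $12$ of $c$. Hence
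\[
\xi(z)\xi(f^nz)=\xi(x)\xi(p)+O(\lambda^k).
\]
For fixed $p$, matching is a bijection $z\mapsto x$ between two sets $D_p$ and $D_p'$, and the sets $D_p$ are disjoint. Lemma~\ref{lem:loop} applies to this bijection, with $\mathcal J=e^{-S_n\ph(p)}(1+O(\lambda^k))$ by \eqref{eq:H}. Also $\nu\{x: d_K(x,c)\le12\}\le Cw$, by \eqref{eq:G} and comparison with a continuous function. Therefore
\[
\nu(1_{D_p}\,\xi\cdot\xi\circ f^n)=e^{S_n\ph(p)}\big(\xi(p)\,\nu(1_{D'_p}\xi)+O(\lambda^kw)\big),
\]
where the error term is present only if $d_K(p,c)\le12$. Such points $p$ are $(I,1)$-separated, so their weights $e^{S_n\ph(p)}$ sum to at most $Cw$. Summing over $p$ gives
\[
|\mu(\xi\cdot\xi\circ f^n)-\Per(\xi)\mu(\xi)|\le C\big(\lambda^kw^2+\epsilon_1(c)+\epsilon_2(c)\big).
\]

By \eqref{eq:mix}, $\mu(\xi\cdot\xi\circ f^n)=\mu(\xi)^2+O(e^{Ck}\theta^n)$. Suppose first that $\xi^\pm\ge1$ on the closed unit ball about $f^{\pm k}c$. Then $\mu(\xi)\ge w/C$ by \eqref{eq:G}. Dividing by $\mu(\xi)$ and using $w\ge e^{-Ck}$, we obtain
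\begin{equation}\label{eq:local}
|\Per(\xi)-\mu(\xi)|\le C\big(\lambda^k+e^{Ck}\theta^n\big)w+C\,\frac{\epsilon_1(c)+\epsilon_2(c)}{w}.
\end{equation}
In general, put $\xi_0^\pm=\max\{0,2-d(\cdot,f^{\pm k}c)\}$ and write $\xi^\pm=(\xi^\pm+\xi_0^\pm)-\xi_0^\pm$. This expresses $\xi$ as a signed sum of four functions of the kind just treated. So \eqref{eq:local} holds for all functions \eqref{eq:test}.

Fix a finite Lipschitz partition of unity $(\eta_j)$ on $X$ whose supports have diameter at most $1$. Put $X_{jl}=f^k(\operatorname{supp}\eta_j)\cap f^{-k}(\operatorname{supp}\eta_l)$, and let $E_{jl}$ be a maximal $(K,1)$-separated subset of $X_{jl}$. On $X_{jl}$, the inequality $d_K\le200$ implies $d_K\le1$, by \eqref{eq:H}. So each point of $X_{jl}$ is within $d_K$-distance $100$ of exactly one $c\in E_{jl}$. Consequently, the functions \eqref{eq:test} with $\xi^-=\eta_j$, $\xi^+=\eta_l$ and $c\in E_{jl}$ sum to $1$.

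Sum \eqref{eq:local} over these functions. By Lemma~\ref{lem:mass} and Proposition~\ref{prop:errors},
\[
|Z_n(\ph)-1|\le C\big(\lambda^k+e^{Ck}\theta^n+n\theta^k\big).
\]
Taking $k=\lfloor\delta n\rfloor$ for a sufficiently small $\delta>0$ completes the proof.
\end{proof}

We now drop the normalization of $\ph$.

\begin{corollary}\label{cor:zeta}
The function $(1-e^{P(\ph)}z)\zeta_\ph(z)$ extends holomorphically and without zeros to $|z|<\theta^{-1}e^{-P(\ph)}$. If $X$ has more than one point, the number of periodic orbits of length exactly $n$ is $n^{-1}e^{nh}(1+O(\theta^n))$, and the number of length at most $n$ is asymptotic to $\frac{e^h}{e^h-1}\frac{e^{nh}}{n}$.
\end{corollary}

\begin{proof}
The function in question equals $\exp\sum_n(Z_n(\ph)-e^{nP(\ph)})z^n/n$, so the first claim follows from Theorem~\ref{thm:count}. If $X$ has more than one point, then $h>0$ by specification. The points of $\Fix(f^n)$ with least period less than $n$ number $O(e^{nh/2})$. This gives the count for length $n$, and summation gives the last claim.
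\end{proof}

\section{Examples from positively expansive maps}\label{s:pos}

Let $T\colon Y\to Y$ be a positively expansive continuous map of a compact metric space. Specification and H\"older functions are defined as in Section~\ref{s:prelim}, using only non-negative times. The map $T$ need not be open, and its minimal cover in the sense of \cite{BHL} need not be reached in finitely many steps.

\begin{corollary}
If $T$ has specification, then Theorem~\ref{A}, Corollary~\ref{cor:zeta} and Theorem~\ref{thm:analytic} hold for $T$. The equilibrium state of each H\"older potential is a H\"older factor of a Young tower with exponential tails.
\end{corollary}

\begin{proof}
Periodic points are dense, so $T$ is surjective. Its natural extension $f\colon X\to X$ is an expansive homeomorphism. It has specification: lengthen the given orbit segments to the left by a bounded amount, trace their projections by a periodic orbit of $T$, and lift that orbit. The projection $X\to Y$ induces bijections on points of period $n$ and on invariant measures, and it preserves entropy. H\"older functions pull back to H\"older functions. So all the statements pass from $f$ to $T$.
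\end{proof}

\begin{example}
Let $A$ be an expanding integer $d\times d$ matrix, let $D\subseteq\Z^d$ be finite, and let $S\subseteq D^{\N}$ be a subshift with specification. Let $Y\subseteq\mathbb R^d/\Z^d$ be the image of $S$ under $(s_j)\mapsto\sum_{j\ge0}A^{-j-1}s_j$. The restriction of $A$ to $Y$ is positively expansive, and it inherits specification from $S$. So it has $e^{nh}(1+O(\theta^n))$ points of period $n$, where $h$ is its own entropy. Here $S$ need not be sofic, the coding may be infinite-to-one, and $Y$ need not be totally disconnected.
\end{example}

\end{document}
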